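# Constant-Factor Approximation of the Euclidean Distortion of a Graph in Subquadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A basic task in the analysis of a network is to represent its vertices by points whose Euclidean distances match the shortest-path distances. The least possible distortion of such a representation is given by a semidefinite program with constraints for every pair of vertices. Even writing this program down takes quadratic time, and the best approximation ratio known below quadratic time has been the $O(\log n)$ of Bourgain's embedding. We show that a constant ratio is attainable in time arbitrarily close to linear. For a weighted graph with $n$ vertices and $m$ edges and any integer $k\ge1$, we compute an embedding whose distortion is within $O(k^{3/2})$ of the optimum, in time $2^{O(k)}mn^{1/k}$ up to logarithmic factors. The procedure alternates between solving a sampled program and hashing its solution to locate the pairs that are still too close. We also prove that, under the Strong Exponential Time Hypothesis, the least distortion cannot be estimated within a factor $1.06$ in time $O(m^{2-\delta})$ for any $\delta>0$.

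**Keywords:** Euclidean distortion, locality-sensitive hashing, semidefinite programming.

## 1 Introduction

Euclidean embeddings of graph distances are used in manifold learning (Tenenbaum et al., 2000), path finding (Cohen et al., 2018) and approximation algorithms (Linial et al., 1995). Their quality is measured by the distortion, and the least distortion available for a graph $G$ is denoted by $c_2(G)$. Bourgain (1985) proved that $c_2(G)=O(\log n)$, which is tight for expanders. Many graphs admit much better embeddings, so one would like an algorithm that competes with $c_2(G)$ on the graph at hand.

Linial et al. (1995) showed that this is possible in polynomial time by semidefinite programming. Their program has order $n^2$ constraints, and the interior point method of Huang et al. (2022) solves it in about $n^{2\omega}$ operations, where $\omega$ is the current exponent of matrix multiplication. Arora et al. (2005) gave a multiplicative weights algorithm whose running time also depends polynomially on the spread of the distances. More recently, Ovsiankin (2026, Corollary 5.3) obtained time $n^3$ at fixed accuracy, up to logarithmic factors.

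Other methods run in nearly linear time on sparse graphs. Bourgain's embedding needs only $O(\log^2n)$ shortest-path computations (Linial et al., 1995), but it guarantees only the ratio $O(\log n)$. Heuristics such as FastMap (Cohen et al., 2018) have no guarantee relative to $c_2(G)$. To our knowledge, it has been open whether a constant ratio, or even a ratio $o(\log n)$, is attainable in subquadratic time.

A faster solver for the full program would not answer this question. Upper bounds on the embedded distances need to be imposed only on edges, but lower bounds concern all pairs. A subquadratic algorithm can neither compute all the graph distances nor inspect all the pairs of its own output, and a single collapsed pair ruins the distortion.

We answer the question with a procedure that we call *sample-and-split*. It stores the distant pairs implicitly, as a union of complete bipartite graphs. In each round it samples from these pairs, finds a Lipschitz map that separates the sample, and hashes the image of that map to split the bipartite graphs. The number of stored pairs falls geometrically. On the other hand, a pair that stays close under most of the maps would remain stored. Hence the concatenation of the maps separates every pair. This gives a constant ratio in time $m^{1+\gamma}$ for every fixed $\gamma>0$. We also show that, under a standard hypothesis, the ratio cannot be brought arbitrarily close to $1$ in subquadratic time.

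Section 2 describes the procedure and states its guarantees. Section 3 gives the lower bound, and Section 4 discusses limitations. All proofs are in the appendices.

## 2 Embedding a graph by sampling and splitting

### 2.1 Problem formulation

Let $G=(V,E)$ be a connected undirected simple graph with $n\ge2$ vertices, $m$ edges and edge lengths $w_{uv}\in[1,W]$. Let $d$ be its shortest-path metric. For an injective map $f$ from $V$ to a Euclidean space, define
$$
\operatorname{dist}(f)=\max_{u\ne v}\frac{\|f(u)-f(v)\|}{d(u,v)}\cdot\max_{u\ne v}\frac{d(u,v)}{\|f(u)-f(v)\|},
\qquad c_2(G)=\min_f\operatorname{dist}(f).
$$
Thus $c_2(G)\le c$ exactly when some $f$ satisfies
$$
\|f(u)-f(v)\|\le w_{uv}\quad(uv\in E),\qquad \|f(u)-f(v)\|\ge d(u,v)/c\quad(u,v\in V).\tag{1}
$$
The first family of constraints says that $f$ is $1$-Lipschitz.

We put $\Lambda=\lceil\log_2(2nW)\rceil$, and $\tilde O(\cdot)$ hides a fixed power of $\Lambda$. Running times are in the real RAM model, with unit cost for elementary functions and for drawing uniform, exponential and Gaussian variables.

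Our first tool treats (1) when the lower bounds concern only an explicit list of pairs.

**Proposition 1.** *Let $\mathcal P$ be a set of pairs of distinct vertices with targets $\ell_{uv}>0$. Suppose that some $1$-Lipschitz Euclidean map $f^*$ has $\|f^*(u)-f^*(v)\|\ge\ell_{uv}$ on $\mathcal P$. Then, with probability $1-O(n^{-3})$, we can find $f:V\to\mathbb R^{O(\log n)}$ such that*
$$
\|f(u)-f(v)\|\le2w_{uv}\quad(uv\in E),\qquad\|f(u)-f(v)\|\ge\ell_{uv}/2\quad(uv\in\mathcal P).\tag{2}
$$
*The algorithm stops in time $\tilde O(m+|\mathcal P|)$ whether or not $f^*$ exists.*

The proof is in Appendix A. After a change of variables, the unknown is a Gram matrix with diagonal entries at most $1$, and the constraints can be met quickly up to an additive error. This error may exceed a small target, so we then shrink the Gram matrix linearly toward the identity. Such shrinkage is a familiar way to bound the spectrum of a covariance estimate from below (Ledoit and Wolf, 2004; Park et al., 2024). Here it turns the additive error into a multiplicative one.

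### 2.2 Explicit form of the procedure

We need two further ingredients. The first stores distant pairs without listing them. A *block* is a triple $(A,B,R)$ with $A,B\subseteq V$, $R>0$ and $d(u,v)\ge R$ for all $(u,v)\in A\times B$. It *contains* a pair if one vertex lies in $A$ and the other in $B$.

**Proposition 2.** *For any integer $K\ge1$, we can construct $\tilde O(Kn^{1/K})$ blocks in time $\tilde O(Kmn^{1/K})$ such that, with probability at least $1-n^{-3}$, every pair $u\ne v$ is contained in a block with $R\ge d(u,v)/(4K)$.*

This is a form of the embedding into $\ell_\infty$ of Matoušek (1996). We include a proof in Appendix B.1.

The second ingredient is a locality-sensitive hash (Indyk and Motwani, 1998) whose collision exponent is quadratic in the distance. This behavior was first achieved by Andoni and Indyk (2006). We need a lower bound that holds at all distances at once.

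**Proposition 3.** *For any integers $\beta,p\ge1$, there is a random map $H:\mathbb R^p\to\{0,1\}^\beta$ such that*
$$
\mathrm P\{H(x)=H(y)\}\ge\tfrac12e^{-\beta\|x-y\|^2}\quad\text{for all }x,y,
$$
$$
\mathrm P\{H(x)=H(y)\}\le e^{-\beta/10}\quad\text{if }\|x-y\|\ge1.
$$
*Drawing $H$ and evaluating it at a point each take time $O(\beta p+\beta2^\beta)$.*

The construction, in Appendix B.2, combines random Fourier features (Rahimi and Recht, 2007) with the exponential-race coupling of distributions (Moulton and Jiang, 2018).

Given an integer $k\ge1$, set
$$
K=25k,\quad\beta=20K,\quad T=\Big\lceil\frac{10\ln n}{K}\Big\rceil,\quad L=\lceil48\cdot11^T\ln n\rceil,\quad Q=\lceil e^{4K}\beta n\rceil.\tag{3}
$$
Since $10\ln11<24$, we have $L=O(n^{24/K}\log n)$. In particular, $L=O(n)$.

**Sample-and-split with a guess $c\ge1$.** Construct the blocks of Proposition 2 and make $L$ copies of each. In every copy, give each vertex an empty label. A pair in $A\times B$ *survives* in a copy as long as its two labels are equal. For $t=1,\dots,T$, perform the following steps.

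1. *Sample.* In every copy $(A,B,R)$ with surviving pairs, draw $Q$ of them independently and uniformly, and give each the target $R/c$. Collect all the drawn pairs in $\mathcal P_t$, keeping the largest target of a repeated pair.
2. *Solve.* Apply Proposition 1 to $\mathcal P_t$ to obtain $f_t$, and check (2). If no map is returned or the check fails, stop and *reject*.
3. *Split.* In every copy $(A,B,R)$, draw a new independent hash $H$ and append $H(2cf_t(u)/R)$ to the label of each vertex $u$.

If no round rejects, *accept* and return
$$
F=T^{-1/2}(f_1,\dots,f_T).
$$

Surviving pairs are never enumerated. To draw one, we choose a class $S$ of equally labeled vertices with probability proportional to $|A\cap S|\,|B\cap S|$, and then choose one vertex uniformly from each of the two intersections.

### 2.3 Main results for the approximation ratio

We first show that a guess that is large enough is accepted.

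**Theorem 1 (Acceptance and running time).** *Sample-and-split runs in time $2^{O(k)}\tilde O(mn^{1/k})$. If $c\ge c_2(G)$, it accepts with probability $1-O(n^{-2})$.*

The next result is the center of the analysis. It controls all pairs, including those that were never sampled.

**Theorem 2 (Bound on the distortion).** *For every $c\ge1$, the probability that sample-and-split accepts and $\operatorname{dist}(F)>72K^{3/2}c$ is $O(n^{-2})$.*

Trying $c=1,2,4,\dots$ gives our main result. The three theorems are proved in Appendix C.

**Theorem 3.** *There is a numerical constant $C$ with the following property. Given $G$ and an integer $k\ge1$, a randomized algorithm computes a map $\widehat F:V\to\mathbb R^{O(\log n)}$ and a number $\Gamma$ in time $2^{O(k)}\tilde O(mn^{1/k})$ such that, with probability $1-O(1/n)$,*
$$
c_2(G)\le\operatorname{dist}(\widehat F)\le\Gamma\le Ck^{3/2}c_2(G).
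$$

We make three comments, assuming for simplicity that $W$ is polynomial in $n$.

First, the exponent of the running time can be taken arbitrarily close to $1$ while the ratio stays constant. If any ratio $\alpha(n)\to\infty$ is allowed, however slowly it grows, then $k\asymp\min\{\alpha^{2/3},\sqrt{\log n}\}$ gives time $m^{1+o(1)}$.

Second, the ratio has two sources. A factor $k$ comes from replacing graph distances by the radii of blocks. A factor $\sqrt k$ comes from hashing, and agrees with the usual trade-off for Euclidean near neighbor search.

Third, on graphs with $m=\tilde O(n)$ the result compares with earlier work as follows.

| Method | Ratio to $c_2(G)$ | Time |
|---|---|---|
| Bourgain (1985), Linial et al. (1995) | $O(\log n)$ | $\tilde O(n)$ |
| Ovsiankin (2026) | $O(1)$ | $\tilde O(n^3)$ |
| Theorem 3, any fixed $\gamma\in(0,1)$ | $O(\gamma^{-3/2})$ | $O(n^{1+\gamma})$ |
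| Theorem 3 | any $\alpha(n)\to\infty$ | $n^{1+o(1)}$ |

## 3 Lower bound: no subquadratic approximation scheme

In polynomial time, $c_2(G)$ can be computed to any accuracy. One may therefore ask whether the constant in Theorem 3 can be replaced by $1+\varepsilon$.

The orthogonal vectors problem asks, for two sets of $N$ binary vectors, whether a vector of the first set is orthogonal to a vector of the second.

**Assumption 1.** *For every $\delta>0$ there is $C_\delta$ such that no bounded-error randomized algorithm solves the orthogonal vectors problem in dimension $C_\delta\log N$ in time $O(N^{2-\delta})$.*

This assumption follows from the randomized Strong Exponential Time Hypothesis (Williams, 2005).

**Theorem 4.** *Let Assumption 1 hold and let $\delta>0$. No bounded-error randomized algorithm running in time $O(m^{2-\delta})$ distinguishes unweighted graphs with $c_2(G)\le2$ from those with $c_2(G)\ge3/\sqrt2$. In particular, none estimates $c_2(G)$ within a factor $1.06$.*

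The proof, in Appendix C.4, starts from the graph that Roditty and Vassilevska Williams (2013) used for the diameter problem. We replace its vertices by large independent sets, so that one distant pair forces a larger distortion.

## 4 Conclusion

The Euclidean distortion of a graph can be approximated within a constant factor in time $m^{1+\gamma}$ for every $\gamma>0$, together with an embedding in logarithmic dimension. Under Assumption 1, the loss of some constant factor in the estimate is unavoidable for every exponent below $2$.

The best ratio for a given exponent remains undetermined. Our upper bound grows as $\gamma^{-3/2}$, whereas the lower bound is a fixed constant and concerns the numerical estimate only. In particular, we do not know whether an absolute constant is attainable in time $m^{1+o(1)}$. The constants in (3) and the hidden powers of $\Lambda$ are also large, so the result is asymptotic and we make no claim about practical speed.

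## A Realization of an explicit list of distance bounds

We use two standard facts.

**Fact 1** (Johnson and Lindenstrauss, 1984; Indyk and Motwani, 1998). *Let $0<\delta\le1/2$. A matrix with $p\ge C\delta^{-2}\log(2J/\zeta)$ rows and independent $N(0,1/p)$ entries preserves the squared norms of $J$ fixed vectors within factors $1\pm\delta$, with probability at least $1-\zeta$.*

**Fact 2** (Lieb and Thirring, 1976). *For $S,P\succeq0$ and $q\ge1$, we have $\operatorname{tr}\{(S^{1/2}PS^{1/2})^q\}\le\operatorname{tr}(S^qP^q)$.*

Proposition 1 rests on the following two lemmas.

**Lemma 1.** *There are $s,\kappa=O(\Lambda^3)$, both at least $1$, with the following property. In time $\tilde O(m)$ we can compute vectors $\phi_u\in\mathbb R^N$ for $u\in V$, with $N\le ns$ and at most $s$ nonzero entries each, such that with probability $1-O(n^{-3})$:*

*(F1) $\|\phi_u-\phi_v\|_1\le\kappa\,d(u,v)$ for all $u,v$.*

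*(F2) For every $1$-Lipschitz Euclidean map $f$ there are vectors $z_a$ with $\|z_a\|\le1$ and $f(u)-f(v)=\sum_a(\phi_{ua}-\phi_{va})z_a$ for all $u,v$.*

This is the dual form of the oblivious routings used to precondition transshipment (Sherman, 2017; Rozhoň et al., 2022).

Let $\mathcal Z=\{Z\in\mathbb R^{N\times N}:Z\succeq0,\ Z_{aa}\le1\text{ for all }a\}$.

**Lemma 2.** *For $j=1,\dots,J$, let $g_j(Z)=\sigma_j(r_j^\top Zr_j-b_j)$, where $\|r_j\|_1=1$, $\sigma_j=\pm1$ and $b_j\in[0,1]$. Let $\nu$ be the total number of nonzero entries of the $r_j$, and let $\eta,\zeta\in(0,1/2]$. Suppose that some $Z^*\in\mathcal Z$ has $g_j(Z^*)\ge0$ for all $j$. Then, with probability at least $1-\zeta$, we can find a matrix $U$ with $g_j(UU^\top)\ge-\eta$ for all $j$.*

*The number of columns of $U$ is polynomial in $\eta^{-1}\log(NJ/\zeta)$. The running time is $N+\nu$ times such a polynomial, whether or not $Z^*$ exists.*

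Lemma 2 is assembled from known techniques. These are multiplicative weights over constraints (Arora et al., 2005), sketched solvers for diagonal constraints (Arora and Kale, 2007; Lee and Padmanabhan, 2020), and the use of Fact 2 and Schatten norms in positive semidefinite programming (Allen-Zhu et al., 2016; Jambulapati et al., 2020). We prove the form we need.

### A.1 Proof of Proposition 1

Assume (F1) and (F2). For a pair $e=uv$ in $E$ or $\mathcal P$, put
$$
\rho_e=\|\phi_u-\phi_v\|_1,\qquad r_e=(\phi_u-\phi_v)/\rho_e.
$$
Applying (F2) to $d(u,\cdot)$ gives $\rho_e\ge d(u,v)$. Since $r_e$ has at most $2s$ nonzero entries and $\|r_e\|_1=1$, we have $1/(2s)\le\|r_e\|^2\le1$.

Let $Z^*\in\mathcal Z$ be the Gram matrix of the vectors that (F2) assigns to $f^*$. It satisfies
$$
r_e^\top Z^*r_e\le\min\{1,w_e^2/\rho_e^2\}\quad(e\in E),\qquad r_e^\top Z^*r_e\ge\ell_e^2/\rho_e^2\quad(e\in\mathcal P).
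$$
In particular $\ell_e\le\rho_e$, and the algorithm stops if this fails. Set $\theta=1/(2\kappa^2)$ and apply Lemma 2 to these constraints with $\eta=\theta/(2s)$ and $\zeta=n^{-3}$. Now shrink toward the identity by defining
$$
\widehat Z=(1-\theta)UU^\top+\theta I,\qquad x_u=\big(\sqrt{1-\theta}\,U^\top\phi_u,\ \sqrt\theta\,\phi_u\big).
$$
Then $\|x_u-x_v\|^2=\rho_e^2\,r_e^\top\widehat Zr_e$. For $e\in\mathcal P$, the identity term absorbs the additive error:
$$
\|x_u-x_v\|^2\ge(1-\theta)\ell_e^2-\eta\rho_e^2+\frac{\theta\rho_e^2}{2s}\ge\frac{\ell_e^2}2.
$$
For $e\in E$, (F1) gives $\rho_e\le\kappa w_e$, and so
$$
\|x_u-x_v\|^2\le w_e^2+(\eta+\theta)\rho_e^2\le2w_e^2.
$$
Projecting the $x_u$ to dimension $O(\log n)$ by Fact 1 with $\delta=1/2$ yields (2).

Finally, $\eta^{-1}=\tilde O(1)$, $N+\nu=\tilde O(m+|\mathcal P|)$, and each $x_u$ has $\tilde O(1)$ nonzero entries. This gives the running time. ∎

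### A.2 Proof of Lemma 1

We construct probability vectors $\psi_u^h$ on $V$, for $h=0,\dots,\Lambda$, such that for some $s_0,b=O(\Lambda)$:

- (a) $\psi^h_u$ has at most $s_0$ nonzero entries, all at vertices within distance $b2^h$ of $u$;
- (b) $\|\psi_u^h-\psi_v^h\|_1\le8s_02^{-h}d(u,v)$.

Let $\psi^0_u$ be the point mass at $u$, and let $\psi^\Lambda_u$ be the point mass at a fixed vertex $o$. Both satisfy (a) and (b).

For each other level we use exponential shifts, as in Miller et al. (2015). Draw independent standard exponential variables $\xi_a$, $a\in V$, and put
$$
y_u(a)=\xi_a-2^{-h}d(u,a),\qquad \omega_u(a)=\Big(1+y_u(a)-\max_{a'}y_u(a')\Big)_+,\qquad\psi^h_u=\frac{\omega_u}{\|\omega_u\|_1}.
$$
Note that $\|\omega_u\|_1\ge1$. Since $y_u(u)\ge0$, the inequality $\omega_u(a)>0$ implies $d(u,a)<2^h(1+\xi_a)$.

To bound the size of the support, let $j<n$. Condition on the set of indices of the $j$ largest values $y_u(a)$ and on all the other values, the largest of which we call $\tau$. By memorylessness, the $j$ values are independent, and each is a standard exponential variable plus a constant that is at least $\tau$. If the support has more than $j$ elements, all these values are below $\tau+1$. This has probability at most $(1-e^{-1})^j$.

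A union bound over vertices and levels now gives (a) with probability $1-O(n^{-3})$, when $s_0$ and $b$ are large multiples of $\Lambda$. Moreover, $|\omega_u(a)-\omega_v(a)|\le2^{1-h}d(u,v)$, so
$$
\|\omega_u-\omega_v\|_1\le4s_02^{-h}d(u,v).
$$
Normalization at most doubles this distance, which proves (b).

To compute level $h$, we need only the $s_0$ largest values $y_u(a)$ at each $u$. If $a$ is among these at $u$, it is also among them at every vertex of a shortest path from $a$ to $u$. They are therefore found in time $\tilde O(m)$ by a multi-source Dijkstra search in which each vertex accepts and forwards at most $s_0$ distinct sources.

Now define
$$
\phi_u=\big(3b2^h\,\psi^h_u\otimes\psi_u^{h+1}\big)_{h=0}^{\Lambda-1},
$$
discarding the coordinates that vanish for all $u$. We may take $s=\Lambda s_0^2$. The $\ell_1$ distance between product distributions is at most the sum of the distances between their factors. Thus (b) gives (F1) with $\kappa=36bs_0\Lambda$.

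By (a), a retained coordinate $(h,a,a')$ has $d(a,a')\le3b2^h$. Hence $z_{h,a,a'}=\{f(a)-f(a')\}/(3b2^h)$ has norm at most $1$. Furthermore,
$$
\sum_{h,a,a'}\phi_u(h,a,a')z_{h,a,a'}=\sum_{h=0}^{\Lambda-1}\sum_a\{\psi^h_u(a)-\psi^{h+1}_u(a)\}f(a)=f(u)-f(o).
$$
This proves (F2). ∎

### A.3 Proof of Lemma 2

Let $\delta\le1/2$ be a small constant multiple of $\eta$. We first solve a problem with a single objective.

**Claim.** *Let $C=\sum_j\gamma_jr_jr_j^\top$ with $\sum_j|\gamma_j|=1$. Within the stated bounds we can find $Z\in\mathcal Z$, in factored form, with $\langle C,Z\rangle\ge\langle C,Z^*\rangle-C_0\delta$, where $C_0$ is a numerical constant.*

*Scaling.* Let $D$ be diagonal with entries $D_a=\sum_j|\gamma_j||r_{ja}|$. Coordinates with $D_a=0$ do not affect $C$, so we delete them and give them zero rows in the output. We have
$$
\operatorname{tr}D=1,\qquad\sum_{a'}|C_{aa'}|\le D_a,\qquad\sum_j|\gamma_j|r_jr_j^\top\preceq D.
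$$
The last relation follows from $(r_j^\top x)^2\le\sum_a|r_{ja}|x_a^2$. Put $u_j=D^{-1/2}r_j$ and $M=\sum_j\gamma_ju_ju_j^\top$. Then $\sum_j|\gamma_j|u_ju_j^\top\preceq I$ and $-I\preceq M\preceq I$.

Append a coordinate $0$ on which $D$, $M$ and the $u_j$ vanish. Extend $D^{1/2}Z^*D^{1/2}$ by a diagonal entry at this coordinate to obtain $X^*\succeq0$ of trace $1$. Then $\langle M,X^*\rangle=\langle C,Z^*\rangle$ and $X^*_{aa}\le D_a$ for $a\ne0$.

*Iteration.* Let $q=2p+1$ be the least odd integer that is at least $\delta^{-1}\ln(N+1)$. Set $\tau=3q/\delta$, $T_0=\lceil q/\delta\rceil$ and $S_0=\tau I$. For $t=1,\dots,T_0$, draw a new Gaussian matrix $\Xi_t$ with $O(\delta^{-2}\log\{NJ/(\delta\zeta)\})$ columns, and put
$$
X_t=\frac{S_{t-1}^{2p}}{\operatorname{tr}S_{t-1}^{2p}},\qquad V_t=\frac{S_{t-1}^p\Xi_t}{\|S_{t-1}^p\Xi_t\|_F},\qquad\widehat X_t=V_tV_t^\top.
$$
Let $Y_t$ be diagonal, with entry $1$ at each $a\neq0$ for which $(\widehat X_t)_{aa}>D_a$ and $0$ elsewhere. Update
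$$
B_t=M-Y_t+2I,\qquad S_t=S_{t-1}+B_t.
$$
The shift by $2I$ ensures $0\preceq B_t\preceq3I$. The matrices $X_t$ and $\widehat X_t$ are never formed. Since $S_t$ is $tM$ plus a diagonal matrix, multiplying a vector by it costs $O(N+\nu)$.

Apply Fact 1, with accuracy $\delta/3$, to the vectors $S_{t-1}^px$, where $x$ is one of the $u_j$ or a coordinate vector. For all these $x$ we obtain $|x^\top(\widehat X_t-X_t)x|\le\delta\,x^\top X_tx$. Consequently,
$$
|\langle M-Y_t,\widehat X_t-X_t\rangle|\le2\delta.\tag{4}
$$
The number of columns of $\Xi_t$ permits a union bound over all iterations of all the calls made below.

*Potential.* Write $S=S_{t-1}$ and $\Delta=S^{-1/2}B_tS^{-1/2}$. Then $0\preceq\Delta\preceq(\delta/q)I$, so $(I+\Delta)^q\preceq I+qe^\delta\Delta$. Fact 2 gives
$$
\operatorname{tr}S_t^q\le\operatorname{tr}S^q+qe^\delta\operatorname{tr}(S^{q-1}B_t).
$$
Let $\|S\|_q=(\operatorname{tr}S^q)^{1/q}$. Hölder's inequality gives $\operatorname{tr}S^{q-1}\le(N+1)^{1/q}\|S\|_q^{q-1}\le e^\delta\|S\|_q^{q-1}$. Taking $q$-th roots above and using $(1+qx)^{1/q}\le1+x$, we get
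$$
\|S_t\|_q\le\|S_{t-1}\|_q+e^{2\delta}\langle X_t,B_t\rangle.
$$
We also have $\|S_0\|_q\le e^\delta\tau$ and $\|S_{T_0}\|_q\ge\tau+\sum_t\langle X^*,B_t\rangle$. Since $\tau\le3T_0$ and $\langle X_t,B_t\rangle\le3$, it follows that
$$
\frac1{T_0}\sum_t\langle X^*-X_t,M-Y_t\rangle\le3(e^\delta-1)+3(e^{2\delta}-1)=O(\delta).\tag{5}
$$
Define
$$
\Psi_t=\langle M-Y_t,\widehat X_t\rangle+\langle Y_t,D\rangle=\langle M,\widehat X_t\rangle-\sum_{a\ne0}\big((\widehat X_t)_{aa}-D_a\big)_+.
$$
By (4), (5) and $\langle Y_t,X^*\rangle\le\langle Y_t,D\rangle$, the average of the $\Psi_t$ is at least $\langle C,Z^*\rangle-C_0\delta$. Choose $t$ with the largest $\Psi_t$.

*Rounding.* For $a\ne0$, let $x_a$ be row $a$ of $V_t$ divided by $\sqrt{D_a}$, and let $\lambda_a=\max\{1,\|x_a\|\}$. Let $Z\in\mathcal Z$ be the Gram matrix of the vectors $x_a/\lambda_a$. Then
$$
|\langle x_a,x_{a'}\rangle-Z_{aa'}|\le\lambda_a\lambda_{a'}-1\le\tfrac12(\lambda_a^2-1)+\tfrac12(\lambda_{a'}^2-1).
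$$
Using $\sum_{a'}|C_{aa'}|\le D_a$, we obtain
$$
\langle C,Z\rangle\ge\langle M,\widehat X_t\rangle-\sum_{a\neq0}D_a(\lambda_a^2-1)=\Psi_t.
$$
This proves the claim.

*All constraints.* Note that $|g_j|\le1$ on $\mathcal Z$. For $i=1,\dots,T_1=\lceil\delta^{-2}\ln(2J)\rceil$, give constraint $j$ the weight $\exp\{-\delta\sum_{i'<i}g_j(Z_{i'})\}$, and let $\pi_j$ be the normalized weights. The claim with $\gamma_j=\pi_j\sigma_j$ gives $Z_i\in\mathcal Z$ with
$$
\sum_j\pi_jg_j(Z_i)\ge-C_0\delta.
$$
Since $e^{-\delta g}\le1-\delta g+\delta^2$ for $|g|\le1$, the total weight grows by a factor of at most $1+(C_0+1)\delta^2$ per step. Comparing one final weight with the total gives
$$
-\delta\sum_ig_j(Z_i)\le\ln J+(C_0+1)\delta^2T_1.
$$
Hence the average of the $Z_i$ has $g_j\ge-(C_0+2)\delta\ge-\eta$ for every $j$. Its factor $U$ is the concatenation of the factors of the $Z_i$, divided by $\sqrt{T_1}$. ∎

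## B Auxiliary results

### B.1 Proof of Proposition 2

For each $i=1,\dots,\Lambda+1$, draw $\lceil80n^{1/K}\ln n\rceil$ independent sets $S$, each containing every vertex independently with probability $2^{-i}$. Compute $d(\cdot,S)$ for each nonempty $S$. For $h=0,\dots,\Lambda$ and $j=0,\dots,K-1$, output
$$
R=\frac{2^h}{2K},\qquad A=\{u:d(u,S)\le jR\},\qquad B=\{u:d(u,S)>(j+1)R\}.
$$
Each triple is a block, because $d(\cdot,S)$ is $1$-Lipschitz. The number of blocks and the running time are as stated.

Fix $u\ne v$ and choose $h$ with $2^h\le d(u,v)<2^{h+1}$, so that $R\ge d(u,v)/(4K)$. For $j=0,\dots,K$, let $O_j$ be the closed ball of radius $jR$, centered at $u$ for even $j$ and at $v$ for odd $j$. Consecutive balls are disjoint, because $(2K-1)R<d(u,v)$. Since $|O_0|=1$ and $|O_K|\le n$, some $j<K$ has
$$
|O_{j+1}|\le n^{1/K}|O_j|.
$$

Choose $i$ with $1/4<2^{-i}|O_{j+1}|\le1/2$. A set drawn at this rate misses $O_{j+1}$ with probability at least $1/2$. Independently, it meets $O_j$ with probability at least $1-\exp(-n^{-1/K}/4)\ge n^{-1/K}/8$. When both events occur, the corresponding block contains the pair.

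All the sets fail with probability at most $n^{-5}$, and a union bound over pairs finishes the proof. ∎

### B.2 Proof of Proposition 3

For $l=1,\dots,\beta$, draw independently $g_l\sim N(0,I_p)$ and $\vartheta_l$ uniform on $[0,\pi]$. Put $a_l(x)=g_l^\top x+\vartheta_l$. Let $P_x$ be the product distribution on $\{0,1\}^\beta$ whose $l$-th bit equals $1$ with probability $\cos^2a_l(x)$. Draw independent standard exponential variables $\xi_z$ for $z\in\{0,1\}^\beta$, and define
$$
H(x)=\arg\min_z\xi_z/P_x(z).
$$
The time bounds are immediate.

Fix $x,y$ and condition on the $g_l$ and $\vartheta_l$. Almost surely $P_x$ and $P_y$ are positive, and $H(x)$ has law $P_x$. Integrating over $\xi_z$ gives
$$
\mathrm P\{H(x)=H(y)=z\}=\Big(\sum_{z'}\max\Big\{\frac{P_x(z')}{P_x(z)},\frac{P_y(z')}{P_y(z)}\Big\}\Big)^{-1}.
$$
This lies between $P_x(z)P_y(z)/\{P_x(z)+P_y(z)\}$ and $\min\{P_x(z),P_y(z)\}$. Let $\mathcal A=\sum_z\sqrt{P_x(z)P_y(z)}$. Summing over $z$ and using the Cauchy–Schwarz inequality, we find that the conditional collision probability lies between $\mathcal A^2/2$ and $\mathcal A$.

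Now $\mathcal A=\prod_l\mathcal A_l$ with independent factors. Writing $a=a_l(x)$ and $a'=a_l(y)$, we have
$$
\mathcal A_l=|\cos a\cos a'|+|\sin a\sin a'|=\max\{|\cos(a-a')|,|\cos(a+a')|\}.
$$
Put $r=\|x-y\|$. Then $a-a'\sim N(0,r^2)$, while $a+a'$ modulo $2\pi$ is uniform and independent of $g_l$. Thus
$$
\mathbb E\mathcal A_l^2\ge\mathbb E\cos^2(a-a')=\tfrac12(1+e^{-2r^2})\ge e^{-r^2},
$$
which gives the lower bound. If $r\ge1$, then
$$
\mathbb E\mathcal A_l^2\le1-\mathbb E\{\sin^2(a-a')\sin^2(a+a')\}=1-\tfrac14(1-e^{-2r^2})\le e^{-1/5}.
$$
Hence $\mathbb E\mathcal A\le e^{-\beta/10}$, which gives the upper bound. ∎

## C Proofs of the theorems

### C.1 Proof of Theorem 1

By Proposition 2 and (3), the number of copies is $\tilde O(Kn^{25/K})=\tilde O(kn^{1/k})$. In one round, each copy needs time $2^{O(k)}\tilde O(n)$ for sorting its labels, sampling and hashing. Hence $|\mathcal P_t|\le2^{O(k)}\tilde O(n^{1+1/k})$. Solving and checking cost $\tilde O(m+|\mathcal P_t|)$. There are $T=O(\log n)$ rounds and $m\ge n-1$, so the time bound follows.

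Suppose that $c\ge c_2(G)$. Every target satisfies $R/c\le d(u,v)/c$, so a solution of (1) serves as $f^*$ in every round. By Proposition 1, the probability of a rejection is $O(Tn^{-3})=O(n^{-2})$. ∎

### C.2 Proof of Theorem 2

Condition on a family of blocks with the property in Proposition 2. For each pair $u\neq v$, designate one block that contains it and has $R\ge d(u,v)/(4K)$.

*Step 1: the copies of designated blocks become empty.* Fix a copy. Let $N_t$ be its number of surviving pairs after round $t$, and set $N_t=0$ if the procedure has rejected by then. Condition on the history before round $t$, with $N_{t-1}>0$.

For a map $\chi:V\to\{0,1\}^\beta$, let $\pi(\chi)$ be the fraction of surviving pairs with $\chi(u)=\chi(v)$. Let $\widehat\pi(\chi)$ be the same fraction among the $Q$ sampled pairs. Call the sample *good* if
$$
\pi(\chi)\le\widehat\pi(\chi)+e^{-2K}\quad\text{for every }\chi.\tag{6}
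$$
By Hoeffding's inequality and a union bound, the sample fails to be good with probability at most
$$
2^{\beta n}\exp(-2Qe^{-4K})\le e^{-\beta n}\le e^{-2K}.
$$

Suppose that the sample is good and that $f_t$ passes the check. Since (6) holds for every map, it applies to $\chi=H(2cf_t(\cdot)/R)$, even though $f_t$ depends on the sample. By (2), every sampled pair is at distance at least $1$ under $2cf_t/R$. The hash is drawn afterwards, so Proposition 3 gives
$$
\mathbb E_H\widehat\pi(\chi)\le e^{-\beta/10}=e^{-2K}.
$$
Adding the three contributions, we obtain
$$
\mathbb E(N_t\mid\text{history})\le3e^{-2K}N_{t-1}\le e^{-K}N_{t-1}.
$$
Therefore $\mathrm P(N_T>0)\le n^2e^{-KT}\le n^{-8}$.

There are at most $n^2L=O(n^3)$ copies of designated blocks. Outside an event of probability $O(n^{-5})$, acceptance thus implies that no pair survives in any of them.

*Step 2: a close pair cannot disappear from all its copies.* Fix a pair $u\ne v$ with designated block $(A,B,R)$. Let $L_t$ be the number of copies of this block in which the pair survives round $t$, so that $L_0=L$. Put
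$$
x_t=2c\|f_t(u)-f_t(v)\|/R.
$$
Given everything that precedes the hashes of round $t$, the variable $L_t$ is binomial with $L_{t-1}$ trials. By Proposition 3, its success probability satisfies $p_t\ge\frac12e^{-\beta x_t^2}$.

A binomial variable with mean $\mu$ falls below $\mu/2$ with probability at most $e^{-\mu/8}$. Hence, outside an event of probability at most $n^2Tn^{-6}$, every pair and every completed round satisfy
$$
p_tL_{t-1}\ge48\ln n\quad\Longrightarrow\quad L_t\ge p_tL_{t-1}/2.\tag{7}
$$

*Step 3: conclusion.* Suppose that the procedure accepts and that neither exceptional event occurs. Assume for contradiction that some pair has $\beta\sum_tx_t^2\le T$. Then, for every $t\le T$,
$$
L\prod_{i\le t}\frac{p_i}2\ge L\,4^{-T}e^{-T}\ge L\,11^{-T}\ge48\ln n.
$$
Induction with (7) gives $L_t\ge L\prod_{i\le t}(p_i/2)$ for all $t$. In particular $L_T>0$, which contradicts Step 1.

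Every pair therefore has $T^{-1}\sum_tx_t^2>1/\beta$. It follows that
$$
\|F(u)-F(v)\|\ge\frac R{2c\sqrt\beta}\ge\frac{d(u,v)}{8cK\sqrt\beta}.
$$
Each $f_t$ is $2$-Lipschitz by the check of (2), and so is $F$. Hence
$$
\operatorname{dist}(F)\le16K\sqrt{20K}\,c\le72K^{3/2}c.
$$
The exceptional events, including that of Proposition 2, have total probability $O(n^{-2})$. ∎

### C.3 Proof of Theorem 3

The map $u\mapsto(d(u,a))_{a\in V}$ shows that $c_2(G)\le\sqrt n$. Run sample-and-split for $c=1,2,4,\dots,2^{\lceil\log_2n\rceil}$. Let $\hat c$ be the first accepted guess, and let $F$ be its output.

By Theorems 1 and 2 and a union bound, with probability $1-O(1/n)$ such a guess exists and satisfies
$$
\hat c<2c_2(G),\qquad\operatorname{dist}(F)\le72K^{3/2}\hat c.
$$
Let $\widehat F$ be the projection of $F$ to dimension $O(\log n)$ given by Fact 1 with $\delta=1/2$ and $\zeta=1/n$. The projection at most doubles the distortion. Set $\Gamma=144K^{3/2}\hat c$. Then
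$$
c_2(G)\le\operatorname{dist}(\widehat F)\le\Gamma\le288K^{3/2}c_2(G).
$$
Since $K=25k$, this is the required ratio. The running time follows from Theorem 1. ∎

### C.4 Proof of Theorem 4

Let $\mathcal X$ and $\mathcal Y$ be sets of $N$ binary vectors of dimension $O(\log N)$. Form a graph with one vertex for each vector of each set, one for each coordinate, and two more vertices $h$ and $h'$. Its edges join:

- each vector to the coordinates at which it equals $1$;
- $h$ to $\mathcal X$, and $h'$ to $\mathcal Y$;
- $h$ and $h'$ to each other and to all the coordinates.

All distances are at most $2$, except that an orthogonal pair $(x,y)\in\mathcal X\times\mathcal Y$ is at distance $3$.

Obtain $G$ by replacing each vertex by an independent set of $64$ vertices and each edge by a complete bipartite graph. Distances between different sets are unchanged, and two vertices of the same set are at distance $2$. The graph has $O(N\log N)$ edges and is built in that time.

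If there is no orthogonal pair, then $G$ has diameter $2$. Mapping its vertices to a regular simplex shows that $c_2(G)\le2$.

Suppose now that $x$ and $y$ are orthogonal, and let $f$ satisfy $d(u,v)\le\|f(u)-f(v)\|\le c\,d(u,v)$ for all $u,v$. Let $S_1,\dots,S_4$ be the sets that replace $x,h,h',y$, in this order. Let $\mu_i$ be the mean of $f$ on $S_i$, and let $v_i$ be the mean of $\|f-\mu_i\|^2$ on $S_i$. Then
$$
v_i=\frac1{2\cdot64^2}\sum_{u,u'\in S_i}\|f(u)-f(u')\|^2\ge\frac{63}{32}.
$$
The mean of $\|f(u)-f(u')\|^2$ over $S_i\times S_j$ equals $\|\mu_i-\mu_j\|^2+v_i+v_j$. It is at most $c^2$ when $j=i+1$, and at least $9$ when $(i,j)=(1,4)$. Therefore
$$
9\le3\sum_{i=1}^3\|\mu_i-\mu_{i+1}\|^2+v_1+v_4\le9c^2-(2v_1+6v_2+6v_3+2v_4)\le9c^2-\frac{63}2.
$$
Thus $c^2\ge9/2$, and $c_2(G)\ge3/\sqrt2$.

An algorithm that distinguishes the two cases in time $O(m^{2-\delta})$, where we may assume $\delta<1$, would solve the orthogonal vectors problem in time $O(N^{2-\delta/2})$ in every dimension $O(\log N)$. This contradicts Assumption 1. The last assertion follows from $3/(2\sqrt2)>1.06$. ∎
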